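\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tS}{\tilde{\Sigma}}
\newcommand{\hS}{\hat{\Sigma}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Lg}{\mathcal{L}}

\begin{document}
\title{Minimal surfaces of genus two in spherical space-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, up to isometry, almost every prism manifold contains exactly two embedded minimal surfaces of genus $2$, and almost every lens space at most one. Ketover-Liokumovich conjectured that each spherical space-form of Heegaard genus $2$ contains exactly one. We disprove this for all such manifolds apart from three examples and part of the icosahedral family.
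\end{abstract}

\maketitle

\section{Introduction}

In 1970, H.B. Lawson \cite{La} proved that embedded minimal surfaces in the round sphere $\Sp$ are Heegaard surfaces, and he conjectured that there is only one of genus $1$. This was confirmed by S. Brendle:

\begin{thm}[Brendle 2013 \cite{B}]\label{brendle}
Every embedded minimal torus in $\Sp$ is a Clifford torus.
\end{thm}

In higher genus, uniqueness is known for surfaces with suitable reflection symmetries (see \cite{KW}). To our knowledge, the minimal surfaces of a given genus $g\geq 2$ have not been classified in any quotient of $\Sp$ that contains one.

The problem has a bearing on topology. Ketover-Liokumovich \cite{KL} combined Theorem \ref{brendle} with min-max theory to retract the space of Heegaard tori in a lens space onto the minimal ones, which gave a new proof of the Smale conjecture for these manifolds. They pointed out that the corresponding classification is missing for the remaining space-forms, and proposed the following.

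\begin{conj}[Ketover-Liokumovich 2023 \cite{KL}]\label{conj}
In a round spherical space-form of Heegaard genus $2$, any two embedded minimal surfaces of genus $2$ are congruent.\footnote{Surfaces of genus $2$ are always closed, connected and orientable. Congruent means related by an isometry of the ambient manifold.}
\end{conj}

The manifolds in question are the quotients $\Sp/G$ with $G$ non-cyclic. They are the prism manifolds $P(m,n)$, indexed by coprime integers $m\geq1$ and $n\geq 2$, and the tetrahedral, octahedral and icosahedral manifolds, each family indexed by one integer \cite{Or}. Write $T^*$, $O^*$ and $I^*$ for the binary polyhedral groups. Our first result is that the conjecture nearly always fails.

\begin{thm}[Non-uniqueness]\label{main1}
Let $M=\Sp/G$ have Heegaard genus $2$. Suppose $G$ is not $T^*$, $O^*$, $I^*$, or $I^*\times\Z_m$ with $m\equiv\pm2 \pmod 5$. Then $M$ contains at least two non-congruent embedded minimal surfaces of genus $2$.
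\end{thm}

Our second result is the classification that takes its place. No assumption is made on the area, index or symmetries of the surfaces.

\begin{thm}[Classification in genus $2$]\label{main2}
Up to congruence,
\begin{enumerate}
\item almost every prism manifold $P(m,n)$ contains exactly two embedded minimal surfaces of genus $2$;
\item almost every lens space $L(p,q)$ contains at most one.
\end{enumerate}
Here ``almost every" means that there are $o(X^2)$ exceptions with both indices at most $X$.\footnote{Theorem \ref{generic} gives an explicit sufficient condition.}
\end{thm}

The surfaces in Theorem \ref{main2} lift to doublings of the Clifford torus, that is, to two nearby copies joined by small catenoidal necks. In a prism manifold the necks form a rectangular lattice for one surface and a centered lattice for the other. Doublings were constructed by gluing by Kapouleas-Yang \cite{KY}, Wiygul \cite{Wi} and Kapouleas-McGrath \cite{KM}, and by min-max by Ketover-Marques-Neves \cite{KMN}. Ketover \cite{K2} obtained genus $2$ examples in lens spaces. Individual counterexamples to Conjecture \ref{conj} can probably be extracted from such constructions. The content of Theorem \ref{main2} is that there are no other surfaces.

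We do not decide Conjecture \ref{conj} for the manifolds excluded in Theorem \ref{main1}. These include the Poincar\'e homology sphere.

We now outline the proofs. The obstruction behind Theorem \ref{main1} is topological. An exceptional Seifert fiber of order $2$ can be pushed across a Heegaard surface in two ways. Doing one and undoing the other gives a loop of Heegaard surfaces which acts on homology by a reflection, and two such reflections generate an infinite group. The isotopies involved are those from the classification of vertical splittings (\cite{BCZ}, \cite{Mo}). On the other hand, the Lusternik-Schnirelman argument of \cite{KL}, which goes back to Marques-Neves \cite{MN}, pulls any loop close to the set of minimal surfaces. If that set were one orbit of the isometry group, the loop would act with finite order. For related work on loops of Heegaard surfaces see \cite{JM} and \cite{Ig}.

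For Theorem \ref{main2} we study an arbitrary sequence of genus $2$ minimal surfaces in quotients collapsing to an interval. As in work of Ritor\'e-Ros \cite{RR} and Viana \cite{V} on index $1$ surfaces, blow-up limits are periodic minimal surfaces in $\R^3$. The difficulty is that the lifts to $\Sp$ satisfy no a priori area bound. We first deduce from the Choi-Wang eigenvalue estimate that the area in the quotient tends to zero. This leaves enough total curvature for only one blow-up point. Next, when the deck group twists irrationally about the two core circles, a surface approaching a core is forced to have a definite amount of area. So the surface avoids the cores, and by examining its closest point to a core we show that it is a doubling. Finally, we prove that a doubling is determined by the limiting position of its neck, and that this position is a critical point of a Green's function.

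The paper is arranged as follows. In Section \ref{loops} we construct the loops of Heegaard surfaces. Section \ref{minmaxsection} states the min-max results we use, and Section \ref{ls} proves Theorem \ref{main1}. In Section \ref{convergence} we show that genus $2$ minimal surfaces are doublings, and in Section \ref{uniqueness} we count the doublings. Two elementary computations are left to the Appendix.

\section{Heegaard surfaces in spherical space-forms}\label{loops}

In Sections \ref{loops}--\ref{ls}, $M=\Sp/G$ has Heegaard genus $2$. Let $\mathcal{H}$ be the space, in the smooth topology, of genus $2$ handlebodies $W\subset M$ whose complement is also a handlebody. A loop in $\mathcal{H}$ induces automorphisms of $H_1(\partial W)$ and of its quotient $H_1(W)$. We call these its \emph{monodromy}.

\subsection{Vertical handlebodies}
We recall the Seifert structure of $M$ (see \cite{Or}). There is a circle action with quotient $S^2$ and three exceptional orbits. Their orders $(\alpha_1,\alpha_2,\alpha_3)$ are $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Let $V_i$ be invariant solid tori about these orbits. The rest of $M$ is a circle bundle over a pair of pants $P$, with fiber $h$.

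A section $\sigma$ over $P$ has oriented boundary curves $q_i\subset\partial V_i$, and the meridian of $V_i$ is $\alpha_iq_i+\beta_ih$ for some integer $\beta_i$ prime to $\alpha_i$. The residues $\beta_i \bmod \alpha_i$ and the sum $e=\sum\beta_i/\alpha_i$ do not depend on $\sigma$, and every triple with these invariants comes from a section. Moreover
\begin{equation}\label{order}
|G|=4|e|\Big(\sum 1/\alpha_i-1\Big)^{-2}.
\end{equation}
Orient the core $f_i$ of $V_i$ so that
\begin{equation}\label{core}
h=\alpha_if_i\quad\mbox{and}\quad q_i=-\beta_if_i\quad\mbox{in } H_1(V_i).
\end{equation}

Let $I\subset S^1$ be an interval. For $J\subset\{1,2,3\}$ with one or two elements, set
\[
W_J(\sigma)=I\cdot\sigma(P)\cup\bigcup_{j\in J}V_j,
\]
with corners rounded. The surface $P$ is obtained from collars of the boundary circles indexed by $J$ by attaching one band. If $c$ is the core arc of this band, then $W_J(\sigma)$ is a regular neighborhood of $\sigma(c)\cup\bigcup_{j\in J}V_j$, and so is a genus $2$ handlebody. Its complement has the same form. Thus $W_J(\sigma)\in\mathcal{H}$.

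\begin{lemma}\label{moves}
Let $i\neq j$, and let $\sigma,\sigma'$ be sections. There are paths in $\mathcal{H}$
\begin{enumerate}
\item from $W_i(\sigma)$ to $W_{ij}(\sigma)$, provided $|\beta_j|=1$, inducing on $H_1$ the same map as the inclusion;
\item from $W_{ij}(\sigma)$ to $W_{ij}(\sigma')$, fixing $f_i$ and $f_j$;
\item from $W_i(\sigma)$ to $W_i(\sigma')$, fixing $f_i$ and sending $\alpha_jq_j+\beta_jh$ to $\alpha_jq'_j+\beta'_jh$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|\beta_j|=1$, then $V_j$ is attached to $W_i(\sigma)$ along a longitudinal annulus, and can be pushed into it. This gives (1). For (2) and (3), move $\sigma(c)$ to $\sigma'(c)$ through sections over the arc $c$. The solid tori do not move, so their cores are fixed.

In (3), $q_j$ is represented by the union of $\sigma(c)$ and an arc in $\partial V_i$. Drag this loop along the isotopy, moving points only along fibers. It ends in the class $q_j'+kh$ for some integer $k$. Since the loop stays in the circle bundle over $P$, we have $q_j=q_j'+kh$ in the homology of that bundle. Comparing the two expressions for the meridian of $V_j$ gives $\beta_j'=\beta_j+k\alpha_j$, which proves (3).
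\end{proof}

\subsection{Loops of infinite order}

\begin{lemma}\label{reflection}
If $\alpha_i=2$ and $j\neq i$, there is a loop based at $W_{ij}$ with monodromy
\[
f_j\mapsto f_j,\qquad f_i\mapsto \alpha_jf_j-f_i .
\]
\end{lemma}

\begin{proof}
Choose $\sigma$ with $\beta_i=1$ and $\sigma'$ with $\beta_i'=-1$, and follow the loop
\[
W_{ij}(\sigma)\to W_j(\sigma)\to W_j(\sigma')\to W_{ij}(\sigma')\to W_{ij}(\sigma).
\]
It fixes $f_j$, and hence $h=\alpha_jf_j$, where $h$ is taken on $\partial V_j$. It sends $2q_i+h$ to $2q_i'-h$. By \eqref{core}, $q_i=-f_i$ and $q_i'=f_i$, and so $f_i\mapsto h-f_i$. By Lemma \ref{moves}(2) the same holds with any section as base point.
\end{proof}

\begin{prop}\label{infinite}
Under the hypotheses of Theorem \ref{main1}, some loop in $\mathcal{H}$ has monodromy of infinite order on $H_1(W)$, and hence on $H_1(\partial W)$.
\end{prop}

\begin{proof}
If $\alpha_1=\alpha_2=2$, Lemma \ref{reflection} gives two loops based at $W_{12}$. In the basis $f_1,f_2$ their product is
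\[
\begin{pmatrix}-1&0\\2&1\end{pmatrix}\begin{pmatrix}1&2\\0&-1\end{pmatrix}=\begin{pmatrix}-1&-2\\2&3\end{pmatrix},
\]
which is unipotent and not the identity.

Now let $(\alpha_1,\alpha_2)=(2,3)$. We claim that $\beta_3\equiv\pm1\pmod{\alpha_3}$. This is automatic if $\alpha_3$ is $3$ or $4$. If $\alpha_3=5$, then $G=I^*\times\Z_m$ with $m=|15\beta_1+10\beta_2+6\beta_3|$ by \eqref{order}, and the claim follows from our hypothesis.

We may therefore choose $\sigma$ with $|\beta_2|=|\beta_3|=1$. Lemma \ref{moves}(1) joins $W_1$ to both $W_{12}$ and $W_{13}$. So the two loops of Lemma \ref{reflection} with $i=1$ act on $H_1(W_1;\mathbb{Q})$, which has basis $q_2,q_3$. Since $q_2+q_3=-q_1=\beta_1f_1$, their matrices are
\[
\begin{pmatrix}1&-t_2\\0&-1\end{pmatrix}\quad\mbox{and}\quad\begin{pmatrix}-1&0\\-t_3&1\end{pmatrix},\qquad t_j=2+\alpha_j\beta_1\beta_j\neq0 .
\]
The product has trace $t_2t_3-2$. If it has finite order, then $0<t_2t_3\leq4$. As $\beta_1$ is odd, either $|t_2|\geq5$ or $t_2=-1$. Hence $t_2=-1$ and $t_3<0$, which means $\beta_1\beta_2=\beta_1\beta_3=-1$. Then $|G|$ is $24$, $48$ or $120$ by \eqref{order}, and $G$ is $T^*$, $O^*$ or $I^*$. These groups were excluded.
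\end{proof}

\section{Min-max theorem}\label{minmaxsection}

We write $|\Sigma|$ for the area of a surface and $N_s(\Sigma)$ for its open $s$-neighborhood. Since $M$ has positive Ricci curvature, any two closed minimal surfaces in $M$ intersect \cite{F}, and every two-sided embedded one is an unstable Heegaard surface \cite{La}.

Let $X$ be a finite cubical complex, $Z\subset X$ a subcomplex, and $\Pi$ the homotopy class relative to $Z$ of a map $\Phi:X\to\mathcal{H}$. Its width is
\[
\omega(\Pi)=\inf_{\Psi\in\Pi}\max_{x\in X}|\partial\Psi(x)|.
\]
A sequence $\Phi_i\in\Pi$ is \emph{minimizing} if its maximal areas tend to $\omega(\Pi)$. In that case, surfaces $\partial\Phi_i(x_i)$ with areas tending to $\omega(\Pi)$ form a \emph{min-max sequence}.

\begin{thm}[Min-max theorem]\label{minmax}
Suppose $\omega(\Pi)>\max_{x\in Z}|\partial\Phi(x)|$.
\begin{enumerate}
\item $\omega(\Pi)$ is the area of a two-sided embedded minimal surface of genus at most $2$.
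\item Let $X=[0,1]$ and $Z=\partial X$. Every minimizing sequence has a subsequence with a min-max sequence $\Sigma_i$ converging as varifolds to $k\Gamma$, where $\Gamma$ is a connected embedded minimal surface and $k$ is a positive integer. Moreover:
\begin{enumerate}
\item Performing neck-pinch surgeries on a genus $2$ Heegaard surface and discarding components yields, up to isotopy, $k$ parallel copies of $\Gamma$ if $\Gamma$ is two-sided, and $k/2$ copies of $\partial N_s(\Gamma)$ if $\Gamma$ is one-sided.
\item If $k=1$, then for each small $s$ and all large $i$, the projection $H_1(\Sigma_i\cap N_s(\Gamma))\to H_1(\Gamma)$ is onto.
\end{enumerate}
\end{enumerate}
\end{thm}

Item (1) is the multiplicity one theorem of Wang-Zhou \cite[Theorem 7.2]{WZ} in positive Ricci curvature. The convergence in (2) and the lifting lemma (b) are due to Simon-Smith (see \cite{CD}, \cite{DP}), and (a) is due to Ketover \cite[Theorem 1.2]{K1}.\footnote{These statements are proved for a tightened minimizing sequence. A min-max sequence of the tightened family differs from one of the original family by diffeomorphisms tending to the identity, so (2) holds as stated.}

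\begin{lemma}\label{width}
Suppose all genus $2$ embedded minimal surfaces in $M$ have the same area $a_0$. Then in Theorem \ref{minmax} we have $\omega(\Pi)=a_0$, and in item (2) we have $k=1$ and $\Gamma$ has genus $2$.
\end{lemma}

\begin{proof}
Two-sided embedded minimal surfaces in $M$ have genus at least $2$. This gives $\omega(\Pi)=a_0$, and by (a) it remains to exclude one-sided $\Gamma$. In that case $k$ is even and $\partial N_s(\Gamma)$ has genus at most $2$. Genus $0$ occurs only in $\mathbb{RP}^3$. In genus $2$ all the surgeries are inessential. As $M$ is irreducible, $\partial N_s(\Gamma)$ would be a Heegaard surface, but $N_s(\Gamma)$ is not a handlebody.

In genus $1$, $\Gamma$ is a Klein bottle, covered by a Clifford torus by Theorem \ref{brendle}. Its complement is a solid torus foliated by the tori $\partial N_s(\Gamma)$, whose areas are less than $2|\Gamma|$. Add a tube crossing $\Gamma$, and open it as $s\to0$. By the catenoid estimate \cite[Sections 2 and 3]{KMN} this gives a genus $2$ Heegaard sweepout with maximal area less than $2|\Gamma|$. Its width is $a_0$, which contradicts $a_0=k|\Gamma|$.
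\end{proof}

\section{Proof of Theorem \ref{main1}}\label{ls}

Let $\mathcal{K}$ be the set of genus $2$ embedded minimal surfaces in $M$. It is non-empty by Theorem \ref{minmax}. Assume that it is a single orbit of the isometry group. Then $\mathcal{K}$ is a compact manifold, on which the varifold metric $\mathbf{F}$ induces the smooth topology. The monodromy of a loop in $\mathcal{K}$ is induced by an isometry of a genus $2$ surface, and so has finite order. We will show that the same is true of every loop in $\mathcal{H}$, contradicting Proposition \ref{infinite}.

\subsection{Surfaces close to a minimal surface}
Fix $\epsilon>0$ so that $N_{4\epsilon}(\Gamma)$ is a tubular neighborhood for each $\Gamma\in\mathcal{K}$, with projection $\pi_\Gamma$. Say that a genus $2$ surface $\Sigma$ is \emph{$(\delta,s)$-close} to $\Gamma$ if $\mathbf{F}(\Sigma,\Gamma)<\delta$ and $H_1(\Sigma\cap N_s(\Gamma))\to H_1(\Gamma)$ is onto. This is an open condition on $\Sigma$.

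\begin{lemma}\label{iso}
If $\delta$ is small and $\Sigma$ is $(\delta,\epsilon)$-close to $\Gamma\in\mathcal{K}$, there is a unique isomorphism $H_1(\Sigma)\to H_1(\Gamma)$ sending $[c]$ to $[\pi_\Gamma(c)]$ for every cycle $c$ in $\Sigma\cap N_{2\epsilon}(\Gamma)$.
\end{lemma}

\begin{proof}
By the coarea formula there is $s\in(2\epsilon,3\epsilon)$ such that $Y=\Sigma\cap \overline{N_s(\Gamma)}$ is a surface with very short boundary. So $\pi_\Gamma$ induces a surjection from $H_1(Y)/H_1(\partial Y)$ onto $H_1(\Gamma)\cong\Z^4$. The first group is free, of rank twice the total genus of $Y$. Hence the surjection is an isomorphism and $Y$ carries all the genus of $\Sigma$. The latter implies that inclusion identifies $H_1(Y)/H_1(\partial Y)$ with $H_1(\Sigma)$. The cycles in $\Sigma\cap N_\epsilon(\Gamma)$ then generate $H_1(\Sigma)$, which gives uniqueness.
\end{proof}

The isomorphism is determined by four cycles in $\Sigma\cap N_\epsilon(\Gamma)$, so it is locally constant in $\Sigma$. If $\Sigma$ is also $(\delta,\epsilon)$-close to $\Gamma'$, then $\Gamma'$ is a small graph over $\Gamma$ and these cycles lie in $N_{2\epsilon}(\Gamma')$. The two isomorphisms therefore differ by transport along a short path in $\mathcal{K}$. By subdividing a loop we obtain:

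\begin{lemma}\label{finite}
If $\delta$ is small, a loop of surfaces, each $(\delta,\epsilon)$-close to some element of $\mathcal{K}$, has monodromy conjugate to that of a loop in $\mathcal{K}$. In particular its monodromy has finite order.
\end{lemma}

\subsection{Lusternik-Schnirelman argument}
Let $\{W_s\}_{s\in S^1}$ be a loop in $\mathcal{H}$. We first extend it to a family of sweepouts. Carry a spine of $W_0$ around the loop, and then return it to its initial position inside $W_0$ by isotopies and edge slides (see \cite{Sc}). Thin neighborhoods of these spines give, after reparameterizing, a loop $W_s'\subset W_s$ with arbitrarily small volumes and boundary areas. The regions between $\partial W_s'$ and $\partial W_s$ form a bundle over $S^1$ with fiber $\partial W_0\times[0,1]$. Its gluing map is isotopic to a level-preserving one \cite{Wa}, so the two loops are homotopic in $\mathcal{H}$.

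Doing the same in the complements, we obtain a map $\Phi$ from the annulus $X=S^1\times[-1,1]$ to $\mathcal{H}$ with $\Phi(s,0)=W_s$. On $\partial X$ the areas are small, and the enclosed volume is nearly zero on one circle and nearly full on the other. By the isoperimetric inequality, Theorem \ref{minmax} applies to $\Phi$ relative to $\partial X$, and also to its restriction to a segment joining the two circles. Both widths equal $a_0$ by Lemma \ref{width}.

Let $\Phi_i$ be a minimizing sequence for the class of $\Phi$, and fix $\delta$ as in Lemma \ref{finite}. Let $U_i\subset X$ be the set of $x$ for which $\partial\Phi_i(x)$ is $(\delta/2,\epsilon/2)$-close to an element of $\mathcal{K}$. We claim that for large $i$, every path joining the two boundary circles meets $U_i$. If not, take paths $\gamma_i$ avoiding $U_i$. Prolong them along $\partial X$ so that they are all homotopic, with fixed endpoints, to one segment. Then $\Phi_i\circ\gamma_i$ is a minimizing sequence for a one-parameter class. By Theorem \ref{minmax}(2) and Lemma \ref{width}, infinitely many $\gamma_i$ do meet $U_i$, a contradiction.

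Thus $\overline{U_i}$ separates the boundary circles, and every neighborhood of $\overline{U_i}$ contains a circle homotopic to the core of $X$. On a small enough neighborhood all the surfaces are $(\delta,\epsilon)$-close to elements of $\mathcal{K}$. The restriction of $\Phi_i$ to such a circle is freely homotopic to $\{W_s\}$, and has monodromy of finite order by Lemma \ref{finite}. This completes the proof of Theorem \ref{main1}. \qed

\section{Convergence to the doubled Clifford torus}\label{convergence}

\subsection{Generic sequences}
Write points of $\Sp\subset\mathbb{C}^2$ as
\[
(\cos r\, e^{i\theta_1},\sin r\, e^{i\theta_2}),\qquad 0\leq r\leq\pi/2.
\]
The level sets of $r$ are flat tori $T_r$, apart from the two \emph{cores} $r=0$ and $r=\pi/2$. The Clifford torus is $T_{\pi/4}$. The group $G$ of $L(p,q)$ is generated by $\mathrm{diag}(e^{2\pi i/p},e^{2\pi iq/p})$. The group $G$ of $P(m,n)$ is generated by $\mathrm{diag}(e^{\pi i/n},e^{-\pi i/n})$ and
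\[
\iota(z_1,z_2)=e^{\pi i/2m}(z_2,z_1).
\]
In both cases let $\Lambda\subset G$ be the subgroup of diagonal elements and $p$ its order. For $P(m,n)$ it has index $2$, and $p=2mn$.

The element of $\Lambda$ which moves a core along itself by $2\pi/p$ rotates the normal plane by some angle $2\pi\vartheta$. We call $\vartheta\in\R/\Z$ the \emph{twist} of that core. The twists of $L(p,q)$ are $q/p$ and $\bar q/p$, where $q\bar q\equiv1 \pmod p$. Both twists of $P(m,n)$ equal $1/p-\bar m/n$, where $m\bar m\equiv1\pmod n$.

A sequence of lens spaces, or of prism manifolds, is \emph{generic} if both twists converge to irrational numbers, and the tori $T_{\pi/4}/\Lambda$, scaled to have area $1$, converge to a flat torus. For prism manifolds the last condition says that $m/n$ has a positive finite limit.

\begin{thm}\label{generic}
Up to congruence, all but finitely many terms of a generic sequence contain at most one embedded minimal surface of genus $2$ in the lens case, and at most two in the prism case.
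\end{thm}

Theorem \ref{main2} follows from Theorems \ref{main1} and \ref{generic} and the count in Lemma \ref{density}.

Fix a generic sequence of manifolds $M$ and genus $2$ embedded minimal surfaces $\Sigma\subset M$. We omit the index of the sequence and pass to subsequences freely. We write $a\ll b$ if $a/b\to0$, $a\lesssim b$ if $a/b$ is bounded, and $a\asymp b$ if $a\lesssim b\lesssim a$.

Let $\tS\subset\Sp$ be the lift of $\Sigma$, and $\hS=\tS/\Lambda$. By \cite{F}, $\tS$ is connected and meets the Clifford torus. Since $\Sigma$ separates $M$, the group $G$ preserves the unit normal $\nu$ of $\tS$. Let $R$ be the larger of $1/p$ and the distance to the cores. At a point of $T_r$, let $\ell_1\leq\ell_2$ be the lengths of a shortest basis of the lattice of $T_r/\Lambda$. Then
\begin{equation}\label{dense}
\ell_2\ll R\quad\mbox{wherever}\quad R\gg1/p.
\end{equation}
Indeed, for each $\epsilon$ there is $N$ such that the first $N$ multiples of the limiting twist are $\epsilon$-dense. So the diameter of $T_r/\Lambda$ is eventually at most $C(\epsilon R+N/p)$.

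We use the following facts about minimal surfaces in $\R^3$.

\begin{enumerate}
\item[(F1)] A minimal lamination of $\R^3$ with bounded curvature consists of parallel planes, or else is one connected properly embedded surface lying in no half-space (\cite{MR3}, \cite{HM}). In the second case smooth convergence to it has multiplicity one, since complete two-sided stable surfaces are flat \cite{FS}.
\item[(F2)] Let $S$ be connected, non-flat and properly embedded, and suppose that its quotient $S/H$ by a discrete group is orientable with finite total curvature (\cite{Os}, \cite{MR1}, \cite{MR2}).
\begin{itemize}
\item If $H$ consists of translations, then $\int_{S/H}|A|^2$ is a positive multiple of $8\pi$. If $H$ is trivial and this integral is $8\pi$, then $S$ is a catenoid.
\item If $H$ is a rank $2$ group of translations, the ends are asymptotic to flat annuli and $\int_{S/H}|A|^2=-4\pi\chi(S/H)$.
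\item If $H$ is generated by a translation or a screw motion, the ends are all planar, all helicoidal, or all of Scherk type (asymptotic to half-planes parallel to the axis). For a screw motion with irrational twist, the normal at every end tends to the direction of the axis.
\end{itemize}
\end{enumerate}

\subsection{Area and curvature}

\begin{lemma}\label{area}
$|\Sigma|\to0$. Consequently $\int_\Sigma|A|^2=8\pi+2|\Sigma|\to8\pi$.
\end{lemma}

\begin{proof}
The identity is the Gauss-Bonnet formula. By Choi-Wang \cite{CW}, the first non-zero eigenvalue of the Laplacian on $\tS$ is at least $1$.

The surface $\hS$ has genus at most $3$. Stretch the collars of its hyperbolic metric. This gives a conformal metric of uniformly bounded geometry, made of boundedly many pieces of bounded diameter and flat cylinders of circumference $1$. Let $b$ be the distance from a point in this metric, minus its median with respect to the original area measure $\mu$. For fixed $t\geq1$, the set $\{|b|\leq2t\}$ is covered by $Ct$ unit balls. So a function with gradient supported in this set and bounded by $1/t$ has Dirichlet energy at most $C/t$.

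The characters of $\Lambda$ define $p$ flat unitary line bundles on $\hS$. Over $\{|b|\leq2t\}$ each is given by boundedly many constant transition functions. By the pigeonhole principle, two of them differ there by $o(1)$. Their quotient comes from a non-trivial character, and has a unit section on this set with gradient $o(1)$. Cut this section off so that it is unchanged on $\{|b|\leq t\}$. The result lifts to a function of mean zero on $\tS$, whence
\[
\mu(\{|b|\leq t\})\leq C/t+o(1).
\]
Now truncate $b/t$ at $\pm1$. This function has energy at most $C/t$, and takes each of the values $\pm1$ on a set of measure at least $|\hS|/2-C/t-o(1)$. The eigenvalue bound gives $|\hS|\leq C'/t+o(1)$, and $t$ was arbitrary.
\end{proof}

If $\max R|A|\to\infty$, we say that \emph{there is a bubble}. In that case let $x_0\in\tS$ be a maximum point, and set $R_0=R(x_0)$ and $\lambda=|A|(x_0)^{-1}\ll R_0$. Let $d$ be the intrinsic distance in $\tS$ to the orbit $Gx_0$. If there is no bubble, we may assume $R|A|\leq C$, and we set $d=\infty$.

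\begin{lemma}\label{bubble}
Suppose there is a bubble.
\begin{enumerate}
\item At scale $\lambda$ about $x_0$, $\tS$ converges with multiplicity one to a non-flat properly embedded surface $\Sigma_\infty$. The group $\Lambda$ converges to a discrete group $\Lambda_\infty$ of translations tangent to the torus through $x_0$. If $\Lambda_\infty$ is trivial, $\Sigma_\infty$ is a catenoid.
\item If $s\gg\lambda$, then $\int_{\Sigma\cap\{d\geq s\}}|A|^2\to0$.
\end{enumerate}
Whether or not there is a bubble,
\begin{equation}\label{curv}
|A|\leq C/\min(R,d).
\end{equation}
\end{lemma}

\begin{proof}
As $R$ is $1$-Lipschitz, the rescaled surfaces have bounded curvature on larger and larger balls, and the convergence follows from (F1). A non-trivial element of $\Lambda$ moves every point by at least $c/p$. If it moves $x_0$ by $O(\lambda)$, its rotation angles are therefore $O(\lambda/R_0)$, and it converges to a translation. The limit group is discrete, because a minimal surface invariant under a line of translations is flat.

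The limit $G_\infty$ of $G$ acts freely, since squares of elements of $G\setminus\Lambda$ are non-trivial. The quotient $\Sigma_\infty/G_\infty$ is orientable, separating, and of finite total curvature. We claim that $\int|A|^2\geq8\pi$ on it. If $G_\infty=\Lambda_\infty$, this is (F2). Otherwise $x_0$ is within $O(\lambda)$ of the Clifford torus and $\ell_1\asymp\lambda$. By genericity $\Lambda_\infty$ then has rank $2$, so the integral equals $-4\pi\chi(\Sigma_\infty/G_\infty)$. A separating surface has an even number of ends of this kind, so $\chi$ is even, and the claim follows. Lemma \ref{area} now gives (2) and the rest of (1).

If \eqref{curv} fails, rescale by $|A|$ at a maximum point $x_1$ of $|A|\min(R,d)$. Then $d(x_1)\gg\lambda$, and intrinsic balls about $x_1$ converge to a complete non-flat minimal surface. By (2), these balls must cover their images in $\Sigma$ with unbounded multiplicity. The limit is then invariant under a line of translations, a contradiction.
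\end{proof}

\subsection{Avoiding the cores}

\begin{lemma}\label{transverse}
There is a constant $K$ such that $\tS$ is eventually transverse to the tori $T_r$ wherever $K/p\leq R\leq1/2$, except possibly where $R_0/2<R<2R_0$ if there is a bubble.
\end{lemma}

\begin{proof}
Otherwise there are points of tangency in this range with $R\gg1/p$. At scale $R$, \eqref{curv} gives a limiting minimal graph $r=f(\theta_1,\theta_2)$, in $\Sp$ or over a cylinder in $\R^3$, with a critical point. By \eqref{dense} and embeddedness, no small translate of $f$ crosses $f$. So each directional derivative of $f$ has a sign. It solves the linearized equation and vanishes at one point, and hence it vanishes identically. But neither a cylinder nor a torus $T_r$ with $r\neq\pi/4$ is minimal.
\end{proof}

\begin{prop}\label{avoid}
$\min_{\tS}R\gg1/p$.
\end{prop}

\begin{proof}
Suppose $\tS$ comes within $O(1/p)$ of a core, say $r=0$. We will bound $|\Sigma|$ from below, contradicting Lemma \ref{area}. In this proof \emph{horizontal} means orthogonal to the core.

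At scale $1/p$, the group converges to one generated by an irrational screw motion, and $\tS$ converges to a non-empty invariant lamination. If the bubble appears in this limit, the convergence holds off a discrete set and the leaves are planes by Lemma \ref{bubble}(2). Otherwise the curvature is bounded. An invariant family of disjoint planes is horizontal. So by (F1) and (F2) we may fix $K$ so large that $\tS$ is nearly horizontal along $r=K/p$.

This level set is non-empty, since $\tS$ reaches the Clifford torus. Along one of its components in $\hS$ the angle $\theta_2$ is monotone. If $\theta_1$ and $\theta_2$ change by $\alpha$ and $\beta$ around this curve, then $|\alpha|\leq K|\beta|/p$. Also $\alpha\in(2\pi/p)\Z$, and $\beta\in2\pi\Z$ if $\alpha=0$. Hence $|\beta|\geq2\pi/K$. By Lemma \ref{transverse} the curve continues outward as an annulus, whose intersection with $T_r/\Lambda$ has length at least $|\beta|\sin r$. The coarea formula bounds $|\Sigma|$ from below, unless there is a bubble with $1/p\ll R_0\ll1$.

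In that case we must cross the level of the bubble. The limit at scale $1/p$ is now flat, so our curve bounds a disk, and some component $D$ of $\tS\cap\{r\leq R_0/2\}$ is a disk meeting the core at a point $y$. No non-trivial element of $G$ preserves $D$, since it would have a fixed point. Rescale so that $R_0=1$. By Lemma \ref{bubble}(2), $\int_D|A|^2\to0$. By the Choi-Schoen curvature estimate \cite{CS}, $D$ converges to a flat disk. This disk is horizontal, as otherwise its rotated copies would cross it.

Fix a large integer $k$, and then a small $\delta>0$. Follow $k$ geodesics $c_i$ of $\tS$ from $y$ in equally spaced directions. Stop each when it reaches $\{d=\delta\}$ or has length $3$. By \eqref{curv} and unique continuation, the intrinsic $\delta/2$-neighborhood of $c_i$ converges to a neighborhood of a radial segment in the horizontal plane. Let $B_i$ be the intrinsic disk of radius $\delta/8$ about the endpoint of $c_i$.

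We claim that the $B_i$ project to disjoint embedded disks in $\Sigma$. Suppose $gB_i$ meets $B_j$ for some $g\in G$. Then $g$ converges to a rotation about the axis. Radial segments approach each other toward the axis, so $gc_i$, followed backward, stays in the intrinsic $\delta/2$-neighborhood of $c_j$. Hence $gy\in D$, and so $g=1$ and $i=j$.

Since $\Sigma$ has bounded total curvature, its intrinsic ball $\{d\leq2\delta\}$ has area at most $C\delta^2$ \cite{Ha}. For large $k$ it cannot contain all the $B_i$, so one of the geodesics has length $3$. By \eqref{dense}, the translates of the corresponding $B_i$ become dense in the torus through its center. By embeddedness and \eqref{curv}, all of $\tS$ is nearly horizontal on that torus. So $\theta_2$ is monotone along the level curve of $\hS$ through the center of $B_i$. It changes by at least $c\delta$, because $B_i$ embeds. This curve continues outward to distance $1/2$ from the core in the original metric, which bounds $|\Sigma|$ from below as before.
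\end{proof}

\subsection{The lowest sheet}
By Proposition \ref{avoid} and \eqref{dense}, $\ell_2\ll R$ everywhere on $\tS$. We will use the following observation.

\begin{lemma}\label{lowest}
Let $S$ be a closed embedded $\Lambda$-invariant surface, and let $r|_S$ attain its minimum at $y$. Suppose that near $y$, $S$ contains a graph $r=f$ over a flat disk centered at $y$ of radius $10|v|$, where $v$ is a lattice vector. Then $f(\cdot+v)=f$. In particular, if the radius is $10\ell_2$, the component through $y$ is a graph over the whole torus.
\end{lemma}

\begin{proof}
The function $f(\cdot+v)-f$ is non-negative at $y$ and non-positive at $y-v$, so it vanishes somewhere. Both graphs lie in $S$, so its zero set is open and closed.
\end{proof}

Let $y$ minimize $r$ on $\tS$. If $d(y)\gg\ell_2$, then \eqref{curv} and Lemma \ref{lowest} show that $\tS$ is a torus, which is false. So there is a bubble, and after moving $x_0$ in its orbit,
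\begin{equation}\label{near}
\mathrm{dist}(y,x_0)\lesssim\ell_2 .
\end{equation}
From now on $\ell_1$ and $\ell_2$ are evaluated at $x_0$, and $v$ is a shortest lattice vector there. Call $x\in\tS$ \emph{periodic} if it is joined to $x+v$ by an arc in $\tS$ of length at most $2\ell_1$.

\begin{lemma}\label{tilt}
Let $K$ be large. Consider a path in $\tS\cap\{d\geq K\ell_1\}$ within distance $O(\ell_2)$ of $x_0$. If one of its points is periodic then all are, and $|\langle\nu,\partial_r\rangle|$ varies along the path by at most $C/K+o(1)$.
\end{lemma}

\begin{proof}
By \eqref{curv}, the sheet through each point of the path is within $C/K$ of a plane at scale $\ell_1$. It either coincides with its translate by $v$ or is disjoint from it, so periodicity is an open and closed condition. At a periodic point, a nearly straight arc from $x$ to $x+v$ projects to a loop in $\hS$, and these loops are all homotopic.

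Let $Y$ be the combination of $\partial_{\theta_1}$ and $\partial_{\theta_2}$ which is a unit vector orthogonal to $v$ at $x_0$. It is a Killing field, so its flux through all these loops is the same. The absolute value of that flux is $\ell_1(|\langle\nu,\partial_r\rangle|+O(1/K)+o(1))$.
\end{proof}

\begin{prop}[Every surface is a doubling]\label{doubling}
Let $\ell^2$ be the area of $T_{\pi/4}/\Lambda$. Then $\Sigma_\infty$ is a catenoid, $\lambda\ll\ell$, and $\hS$ lies within $o(\ell)$ of the Clifford torus. It consists of two graphs over this torus with gradients tending to zero, joined by annular necks of diameter $o(\ell)$ about the points of $Gx_0/\Lambda$. At each scale $\lambda\ll s\ll\ell$, the ends of a neck converge to planes through its center.
\end{prop}

\begin{proof}
If $\Lambda_\infty$ has rank $2$, then $\lambda\asymp\ell_2$. By \eqref{near}, $\Sigma_\infty$ lies in a half-space, contradicting (F1).

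Suppose the rank is $1$, so that $\lambda\asymp\ell_1\ll\ell_2$. By (F1), $r(x_0)-r(y)\gg\ell_1$, and so $y$ is periodic by Lemma \ref{lowest}. Applying Lemma \ref{tilt} along a shortest path from $y$ to $Gx_0$, we see that one end of $\Sigma_\infty$ is of Scherk type. By (F2) all ends are. By (F1), one of them is asymptotic to a half-plane along which $r$ decreases linearly. Start far out on this end and follow $-\nabla r$ in $\tS$. As $r$ decreases we remain in $\{d\geq K\ell_1\}$, and by Lemma \ref{tilt} the rate of decrease stays bounded below. We can thus descend by any fixed multiple of $\ell_2$, contradicting \eqref{near}.

Hence $\lambda\ll\ell_1$ and $\Sigma_\infty$ is a catenoid. At any scale $\lambda\ll s\lesssim\ell_1$, the covering $\tS\to\Sigma$ has bounded multiplicity on bounded sets. By Lemma \ref{bubble}, $\tS$ therefore converges to parallel planes away from $Gx_0$. It follows (cf. \cite[Section 3]{CKM}) that for $\lambda\ll s\ll\ell_1$ the component of $\tS\cap B_s(x_0)$ through $x_0$ is an annulus, whose ends converge at all intermediate scales to planes through $x_0$.

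Let $s/\ell_1\to0$ slowly. Remove this annulus and its $G$-translates, and span each boundary circle by a small minimal graph. By the maximum principle, the resulting piecewise smooth surface $\tS^*$ is embedded. Its normal varies by $o(1)$ over distances $O(\ell_1)$.

Let $S$ be the preimage of a component of $\tS^*/\Lambda$, and let $y'$ minimize $r$ on $S$. As in \eqref{near}, $y'$ lies within $O(\ell_2)$ of a neck, which we may take to be the one at $x_0$. We claim that $S$ is a graph over the whole torus with gradient $o(1)$. If $\ell_1\asymp\ell_2$, this is Lemma \ref{lowest}. If $\ell_1\ll\ell_2$, that lemma shows that $y'$ is periodic. Travel from $y'$ in $S$ in both directions orthogonal to $v$. As long as $S$ is nearly tangent to the tori, a distance $O(\ell_2)$ takes us past only boundedly many rows $x+\Z v$ with $x\in Gx_0$. The normal changes by $o(1)$ across each row, and Lemma \ref{tilt} applies between rows. So $S$ remains periodic and nearly tangent to the tori, and Lemma \ref{lowest} proves the claim.

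Each neck joins two different graphs. Since $\hS$ is connected, has one or two necks, and meets the Clifford torus, it lies within $o(\ell_2)$ of that torus. There $\ell_1\asymp\ell_2\asymp\ell$ by genericity. In the lens case there is one neck, and so there are two graphs. In the prism case there are two necks, and so two or three graphs. If there were three, $\iota$ would preserve the middle one and reverse its normal, which is impossible.
\end{proof}

\section{Uniqueness of doublings}\label{uniqueness}

In this section we prove Theorem \ref{generic}. The matching and balancing conditions below are the ones used to construct doublings in \cite{KY} and \cite{KM}. Here we show that they are necessary, and that they determine the surface.

\subsection{The equation for the sheets}
Set $\theta_1=\ell(x_1+x_2)$, $\theta_2=\ell(x_1-x_2)$ and $r=\pi/4-\ell z$, and divide lengths by $\ell$. The metric becomes
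\[
dz^2+dx_1^2+dx_2^2+2\sin(2\ell z)\,dx_1dx_2,
\]
where $x$ ranges over a flat torus $T$ of area $1$. In the prism case $T=\R^2/(a\Z\times b\Z)$, with $a=b^{-1}=\sqrt{n/m}$, and
\[
\iota(x_1,x_2,z)=(x_1+a/2,-x_2,-z).
\]
A graph $z=u(x)$ has area integrand
\[
F(u,\nabla u)=\big(\cos^2(2\ell u)+|\nabla u|^2-2\sin(2\ell u)\,\partial_1u\,\partial_2u\big)^{1/2}.
\]
It is minimal when $\mathrm{div}\,F_{\nabla u}=F_u$. For bounded gradient and small $u$, this equation reads
\begin{equation}\label{mse}
\begin{gathered}
\Delta u+4\ell^2u=Q(u),\\
|Q(u)|\lesssim(|\nabla u|^2+|u|)|\nabla^2u|+|\nabla u|^2+|u|^3 .
\end{gathered}
\end{equation}

We treat the two cases together. In the prism case, let $\mathbf{T}=T$, let $u$ be the height of the upper sheet, and let $\xi_1$ and $\xi_2=\iota\xi_1$ be the positions of the necks. The lower sheet is the graph of $-u\circ\iota$. In the lens case, let $\mathbf{T}$ be two copies of $T$, and let $\xi_1,\xi_2$ be the position of the neck in each copy. Let $u$ be the height of the upper sheet on the first copy, and minus the height of the lower sheet on the second (where $\ell$ is replaced by $-\ell$).

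In both cases $u$ describes the two ends of one neck near $\xi_1$ and near $\xi_2$. Each component of $\mathbf{T}$ contains $k$ of these two points, where $k=2$ or $k=1$ respectively. Let $\rho$ be the distance to $\{\xi_1,\xi_2\}$.

\begin{lemma}\label{gradient}
The limit catenoid has axis $\partial_z$. Moreover $u$ extends to $\{\rho\geq C\lambda\}$, with $|\nabla u|\lesssim\lambda/\rho$.
\end{lemma}

\begin{proof}
We work on one component of $\mathbf{T}$. Let $\rho_1$ be least such that the sheet continues as a graph with $|\nabla u|\leq1$ over $\{\rho\geq\rho_1\}$. By Proposition \ref{doubling}, $\lambda\lesssim\rho_1\ll1$, and the slope $1$ is attained where $\rho=\rho_1$. We claim that $B:=\max\rho|\nabla u|\lesssim\rho_1$.

Suppose instead that $B\gg\rho_1$, and let $\bar u$ be the mean of $u$. Then $|u-\bar u|\lesssim B(1+|\log\rho|)$ and $\int|\nabla u|^2\lesssim B$. Also $F_u=-c\,\ell^2u+O(\ell|\nabla u|^2)$ with $c\asymp1$. Integrating the equation gives $|\int F_u|\lesssim\rho_1$. It follows that $\ell^2|\bar u|\ll B$, and hence that $\int|F_u|\ll B$ and $\rho^2|F_u|\ll B$. In particular the flux of $F_{\nabla u}$ through every circle about $\xi_i$ is $o(B)$.

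Let $B$ be attained where $\rho=s$, so that $s\geq B\gg\rho_1$. If $B\ll s$, rescale the domain by $s$, subtract a constant from $u$, and divide by $B$. The limit is a non-constant harmonic function on a punctured plane or torus, with gradient at most $1/\rho$ and no flux at the punctures. No such function exists. If $B\asymp s$, then $s\to0$ and the sheet converges at scale $s$ to a plane of non-zero slope. This contradicts $|\nabla u|\leq B/\rho$, and the claim is proved.

At scale $\rho_1$, the limit of the sheet now has slope $1$ somewhere and slope tending to $0$ at infinity. So it is not a plane. Hence $\rho_1\asymp\lambda$, and the ends of the catenoid are horizontal.
\end{proof}

The \emph{waist} of the neck is the curve on which $\nu\perp\partial_z$. Let $2\pi\tau$ be its length, and redefine $\xi_1$ (and with it $\xi_2$) so that $(\xi_1,\zeta)$ is its barycenter. At scale $\tau$ about this point, the surface converges to the catenoid $\rho=\cosh z$. Put $\Lg=\log(1/\tau)$. By Lemma \ref{gradient}, the oscillation of $z$ on $\hS$ is $O(\tau\Lg)$, and $z$ vanishes somewhere. Integrating the equation as above gives $\ell^2|\bar u|\lesssim\tau$. Interior estimates then give, for $\rho\geq2\tau$,
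\begin{equation}\label{bounds}
|u|\lesssim\tau\Lg,\qquad|\nabla^ju|\lesssim\tau\rho^{-j}\quad(j\geq1).
\end{equation}

\subsection{Size and position of the neck}
Let $\Gr$ be the Green's function of the limit of the tori $T$, normalized by $\Delta\Gr=2\pi(\delta_0-1)$ and $\int\Gr=0$. In statements about limits, $a$, $b$ and $\xi_i$ stand for their limiting values. Put $\rho_*=\tau^{2/3}$.

For a function $f$ on $\{\rho\geq2\tau\}\subset\mathbf{T}$, let $f_i(\rho)$ be its average over the circle of radius $\rho$ about $\xi_i$. Define
\[
\alpha_i=\rho_*f_i'(\rho_*),\qquad\beta_i=f_i(\rho_*)-\alpha_i\log(\rho_*/\tau).
\]
On each component of $\mathbf{T}$, let $\bar f$ be the mean of $f$ over $\{\rho\geq\rho_*\}$.

\begin{lemma}[Matching]\label{matching}
Suppose $|f|\lesssim\Lg$, $|\nabla f|\lesssim1/\rho$, $|\alpha_1-\alpha_2|\lesssim\tau^{1/3}$, and
\[
\Delta f+4\ell^2f=E+O(\tau^2\rho^{-4}+\tau^{1/2}\rho^{-2}).
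\]
Suppose that $E$ vanishes within a fixed distance of the $\xi_i$, has integral zero on each component, and converges uniformly. Let $\alpha=\lim\alpha_1$. Then:
\begin{enumerate}
\item For $\rho$ below a fixed constant,
\begin{align*}
\rho f_i'(\rho)&=\alpha_i+O(\tau^2\rho^{-2}+\rho+\tau^{1/3}),\\
f_i(\rho)&=\alpha_i\log(\rho/\tau)+\beta_i+O(\tau^2\rho^{-2}+\rho)+o(1).
\end{align*}
\item $4\ell^2\bar f=2\pi k\alpha_1+O(\tau^{1/3})$. Away from the $\xi_i$, the function $f-\bar f$ converges in $C^1$ to the solution of mean zero of
\[
\Delta\phi=\lim E+2\pi\alpha\Big(\sum\delta_{\xi_i}-k\Big).
\]
\item If $\ell^{-2}\lesssim\Lg$, and $\phi_i$ is the value of $\phi-\alpha\log\rho$ at $\xi_i$, then
\begin{equation}\label{match}
\alpha_1\Big(\Lg-\frac{k\pi}{2\ell^2}\Big)+\beta_i=\phi_i+o(1),\qquad i=1,2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Integrating the equation over $\{\rho\geq\rho_*\}$ gives the formula for $\bar f$. The gradient bound gives $|f-\bar f|\lesssim1+|\log\rho|$, and so $\ell^2|f|\lesssim1+|\log\rho|$. Average the equation over circles about $\xi_i$, and integrate twice from $\rho_*$. This gives (1). The convergence in (2) follows from interior estimates. The singularities of the limit are logarithmic by the gradient bound, and their coefficient is $\alpha$ by (1). Finally, compare (1) and (2) on a circle of fixed small radius, and let the radius tend to zero. We get $\alpha_i\Lg+\beta_i=\bar f+\phi_i+o(1)$, which is \eqref{match}.
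\end{proof}

On each component of $\mathbf{T}$, let $H$ be the sum of $\Gr(\cdot-\xi_i)$ over the points $\xi_i$ in that component. As $\Gr$ is even, $H-\log\rho$ takes the same value $H_*$ at $\xi_1$ and at $\xi_2$.

\begin{prop}\label{position}
We have $\zeta\ll\tau$ and
\begin{equation}\label{size}
\Lg-\frac{k\pi}{2\ell^2}\to H_*-\log2 .
\end{equation}
In the prism case, $\partial_2\Gr(\xi_1-\xi_2)=0$ in the limit.
\end{prop}

\begin{proof}
We apply Lemma \ref{matching} to $f=u/\tau$ with $E=0$. In view of \eqref{mse} and \eqref{bounds}, only the condition on $\alpha_1-\alpha_2$ needs checking. Let $\mathcal{N}$ be the part of the neck with $\rho\leq\rho_*$. The first variation formula for $\partial_z$ gives
\begin{equation}\label{vertical}
\oint_{|x-\xi_1|=\rho_*}F_{\nabla u}\cdot\mathbf{n}-\oint_{|x-\xi_2|=\rho_*}F_{\nabla u}\cdot\mathbf{n}=\int_{\mathcal{N}}\mathrm{div}_{\mathcal{N}}\,\partial_z .
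\end{equation}
The left side is $2\pi\tau(\alpha_1-\alpha_2)+O(\tau^{5/3})$, and the right side is $O(\rho_*^2)=O(\tau^{4/3})$, as required.

Compare item (1) at $\rho=K\tau$ with $\mathrm{arccosh}\,K=\log2K+O(K^{-2})$, and let $K\to\infty$. We find
\[
\alpha=1,\qquad\beta_1=\log2+\zeta/\tau+o(1),\qquad\beta_2=\log2-\zeta/\tau+o(1).
\]
Item (2) gives $\phi=H$ and $\ell^{-2}\lesssim\Lg$. The difference and the sum of the two equations \eqref{match} give the first two assertions.

In the prism case we also use the Killing field $\partial_2$. Its flux through the curve on a graph lying over the circle $|x-\xi_1|=\delta$ is, up to a fixed sign,
\begin{equation}\label{horizontal}
\begin{split}
J(u)&=\oint\big(\partial_2u\,F_{\nabla u}\cdot\mathbf{n}-F\,\mathbf{n}_2\big)\\
&=\oint\big(\partial_2u\,\partial_{\mathbf{n}}u-\tfrac12|\nabla u|^2\mathbf{n}_2+2\ell^2u^2\mathbf{n}_2\big)+\mbox{cubic terms}.
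\end{split}
\end{equation}
The curves on the two sheets together bound the neck, so
\begin{equation}\label{balance}
J(u)+J(-u\circ\iota)=0 .
\end{equation}
Fix $\delta$, divide by $\tau^2$, and pass to the limit. Since $\oint\mathbf{n}_2=0$ and $\ell^2|\bar u|\lesssim\tau$, the term $2\ell^2u^2\mathbf{n}_2$ contributes $O(\delta|\log\delta|)$. Now let $\delta\to0$. Because $H\circ\iota=H$, both terms of \eqref{balance} tend to
\[
2\pi\,\partial_2(H-\log\rho)(\xi_1)=2\pi\,\partial_2\Gr(\xi_1-\xi_2).\qedhere
\]
\end{proof}

We can now normalize the position of the neck. In the lens case all translations of $T$ are isometries of $M$, and we take $\xi_1=0$. In the prism case translations in $x_1$ are isometries, and we take $\xi_1=(0,\eta)$. Then $\xi_1-\xi_2=(a/2,2\eta)$ in $T$. By Proposition \ref{position} and Lemma \ref{green}, $\eta$ converges to a multiple of $b/4$. Translation by $(0,b/2)$ normalizes $G$, so we may assume that
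\begin{equation}\label{two}
\eta\to0\quad\mbox{or}\quad\eta\to b/4 .
\end{equation}

\subsection{Comparing two doublings}

\begin{prop}\label{unique}
Let $\Sigma$ and $\Sigma'$ be two normalized sequences of genus $2$ embedded minimal surfaces in the same generic sequence of manifolds. In the prism case, assume that they have the same limit in \eqref{two}. Then $\Sigma=\Sigma'$ for all but finitely many terms.
\end{prop}

\begin{proof}
Suppose not. We use primes for the data of $\Sigma'$. By Proposition \ref{position}, $\tau'/\tau\to1$ and $\zeta,\zeta'\ll\tau$.

We first align the necks. In the lens case set $t=0$ and $\psi_t=\mathrm{id}$. In the prism case set $t=\eta'-\eta$ and
\[
\psi_t(x_1,x_2)=(x_1,x_2+t\chi(x_1)),
\]
where $\chi=1$ near $0$ and $\chi(x_1+a/2)=-\chi(x_1)$. The map $\psi_t$ preserves area, commutes with $\iota$, and near $\xi_i$ is the translation taking $\xi_i$ to $\xi_i'$. After translation by $(0,-t)$, the neck of $\Sigma'$ is still minimal. It is the normal graph of a function $w$ over the part $\rho\leq4\tau$ of the neck of $\Sigma$. Set
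\[
N=\max|w|+\max_{\rho\geq2\tau}\rho\,|\nabla(u'\circ\psi_t-u)|+\tau|t|>0,\qquad f=\frac{u'\circ\psi_t-u}{N},
\]
and let $\hat t=\lim\tau t/N$. We will show that all three terms in $N$ are $o(N)$.

\emph{The hypotheses of Lemma \ref{matching}.} By construction $|\nabla f|\leq1/\rho$ and $|f|\lesssim\log(\rho/\tau)$. Both $f$ and $w$ solve linear elliptic equations, obtained by subtracting two minimal surface equations. As $\ell^2\Lg$ is bounded by \eqref{size}, interior estimates give $|\nabla^2f|\lesssim\rho^{-2}$. By \eqref{mse} and \eqref{bounds}, $f$ satisfies the equation of Lemma \ref{matching} with
\[
E=N^{-1}\big(\Delta(u'\circ\psi_t)-(\Delta u')\circ\psi_t\big).
\]
This function vanishes near the $\xi_i$. It has integral zero by the divergence theorem, since $\psi_t$ preserves area.

To identify the limit of $E$, let $H^t$ be the function $H$ formed with the points $\psi_t(\xi_i)$, and put $\dot H=\frac{d}{dt}|_{t=0}\,H^t\circ\psi_t$. Then $\dot H$ is smooth and has mean zero, and $E\to\hat t\,\Delta\dot H$. In the lens case $\dot H=0$. In the prism case $\dot H\circ\iota=\dot H$, and
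\begin{equation}\label{dotH}
\dot H=2\,\partial_2\Gr(\cdot-\xi_2)\quad\mbox{near }\xi_1 .
\end{equation}
In particular $\dot H(\xi_i)=0$, by Proposition \ref{position}.

Next subtract the identities \eqref{vertical} for the two aligned necks. The left sides differ by $2\pi N(\alpha_1-\alpha_2)+O(N\tau^{2/3})$. The integrand on the right is a smooth function of the point and the tangent plane. So the right sides differ by at most $CN\int_{\mathcal{N}}(\Lg+1/\rho)\lesssim N\rho_*$. Thus Lemma \ref{matching} applies, with
\[
\phi=\alpha H+\hat t\,\dot H,\qquad\phi_1=\phi_2=\alpha H_* .
\]
Combining \eqref{match} with \eqref{size}, we obtain
\begin{equation}\label{beta}
\lim\beta_1=\lim\beta_2=\alpha\log2 .
\end{equation}

\emph{The neck.} At scale $\tau$, the functions $w/N$ and $f$ converge to a Jacobi field on the whole catenoid, with at most logarithmic growth. By separation of variables, such a field comes from a translation and a dilation. The horizontal part of the translation vanishes, since the barycenters of the two waists were aligned. Let $c$ be the coefficient of the dilation and $c'$ that of the vertical translation. Since
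\[
\partial_\tau\big(\tau\log(2\rho/\tau)\big)=\log(\rho/\tau)+\log2-1,
\]
Lemma \ref{matching}(1) gives $\alpha=c$, and
\[
\lim\beta_1=c(\log2-1)+c',\qquad\lim\beta_2=c(\log2-1)-c'.
\]
Comparing with \eqref{beta} gives $c=c'=0$. So the Jacobi field vanishes, and $\alpha=0$.

\emph{The position.} In the prism case, subtract the identities \eqref{balance} for the two aligned surfaces and divide by $\tau N$. Pass to the limit in \eqref{horizontal}, and then let $\delta\to0$ as before. Each sheet contributes $2\pi\,\partial_2\phi(\xi_1)$. By \eqref{dotH} this gives
\[
\hat t\,\partial_2^2\Gr(\xi_1-\xi_2)=0 .
\]
By Lemma \ref{green}, $\hat t=0$. So $\phi=0$ in both cases.

We have shown that $\max|w|+\tau|t|\ll N$, and that $\rho|\nabla f|\to0$ where $\rho\asymp\tau$ or $\rho\asymp1$. At an intermediate scale, $f$ converges modulo constants to a harmonic function on the punctured plane with gradient at most $1/\rho$. Its flux is $2\pi\alpha=0$ by Lemma \ref{matching}(1), so it is constant. Hence $\rho|\nabla f|\to0$ uniformly, which contradicts the definition of $N$.
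\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Suppose infinitely many terms contain two non-congruent surfaces in the lens case, or three in the prism case. Pass to a subsequence and normalize the surfaces as above. In the prism case, two of the three have the same limit in \eqref{two}. In either case Proposition \ref{unique} gives a contradiction.
\end{proof}

\section{Appendix}

\begin{lemma}\label{green}
On $\R^2/(a\Z\times b\Z)$, the function $g(y)=\partial_2\Gr(a/2,y)$ vanishes exactly at the multiples of $b/2$, and these zeros are simple.
\end{lemma}

\begin{proof}
The function $g$ is odd and $b$-periodic, so it vanishes at $0$ and $b/2$. Up to an additive constant, $\partial_2^2\Gr$ is the real part of the Weierstrass function $\wp(x_1+ix_2)$. For a rectangular lattice, $\wp$ is real and strictly decreasing on the segment from $a/2$ to $(a+ib)/2$. So $g$ is strictly concave on $[0,b/2]$, which gives both assertions.
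\end{proof}

\begin{lemma}\label{density}
A set of prism manifolds $P(m,n)$, or of lens spaces $L(p,q)$, which contains no generic sequence has $o(X^2)$ members with both indices at most $X$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. Discard the prism manifolds with $m/n\notin[\epsilon,1/\epsilon]$. There are $O(\epsilon X^2)$ of them. Also discard the lens spaces for which $y\equiv qx\pmod p$ has a non-zero integer solution of length at most $\epsilon\sqrt p$. A given pair $(x,y)$ with $\gcd(x,p)=d$ is a solution for at most $d$ values of $q$, and for none unless $d\mid y$. So at most $C\epsilon^2p\sum_{d\mid p}1/d$ values of $q$ are discarded for each $p$, and $O(\epsilon^2X^2)$ in all.

For the remaining members, the scaled tori $T_{\pi/4}/\Lambda$ lie in a compact family. Assign to each member the point $(q/p,\bar q/p)$ or $(\bar m/n,\bar m/n)$ of $(\R/\Z)^2$. By hypothesis, every point in the closure of this set has a rational coordinate. Cover $\mathbb{Q}/\Z$ by open intervals of total length $\epsilon^2$. By compactness, finitely many of the intervals contain a coordinate of every assigned point. Inversion permutes the units modulo $p$, and modulo $n$. So there remain $O(\epsilon^2p)+O_\epsilon(1)$ values of $q$ for each $p$, and $O(\epsilon n)+O_\epsilon(1)$ values of $m$ for each $n$. The total is $O(\epsilon X^2)+O_\epsilon(X)$, and $\epsilon$ was arbitrary.
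\end{proof}

\end{document}
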